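\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remar}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{K\"{a}hler}
\newcommand{\Mb}{\overline{M}}
\newcommand{\del}{\partial}
\newcommand{\ddb}{\tfrac{i}{2}\partial\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{On closed formulas for Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a Ricci-flat \K\ metric on a projective manifold can be written in finite terms. We prove that none of its local potentials is an elementary function of the algebraic coordinates and their conjugates, and that its coefficients are algebraic functions only when it is flat. In particular, no Ricci-flat \K\ metric on a projective K3 surface or on a smooth quintic threefold is algebraic on any open set.
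\end{abstract}

\maketitle

\section{Introduction}

By Yau's solution of the Calabi conjecture \cite{yau}, every \K\ class on a compact \K\ manifold with vanishing real first Chern class contains exactly one Ricci-flat metric. The proof does not say what this metric is. Apart from the flat ones, no example has been written down in finite terms. One works instead with approximations, such as those of Donaldson \cite{do} and of Headrick and Nassar \cite{hn}, or with infinite expansions \cite{ktz}; see \cite{dou} for a survey. This is commonly expected to be unavoidable. However, to the best of our knowledge, the following folklore question has not been answered for any simply connected example.

\vskip 0.3cm
\noindent
{\bf Problem:} Let $g$ be a non-flat Ricci-flat \K\ metric on a projective manifold. Can $g$ have a \K\ potential which is an elementary function of the affine coordinates and their conjugates? Can the coefficients of $g$ be algebraic functions of them?
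\vskip 0.3cm

Without compactness both things happen. The Eguchi--Hanson metric is algebraic and has the elementary potential
$$\sqrt{1+r^2}+\log r-\log\big(1+\sqrt{1+r^2}\big),\qquad r=|z_1|^2+|z_2|^2 .$$
The Taub--NUT metric on $\C^2$ has the potential $a+b+m(a^2+b^2)$, where $a=|z_1|^2/\theta$, $b=|z_2|^2\theta$ and $\theta$ solves $\log\theta=2m(a-b)$ (see \cite{lb}).

The known negative results concern metrics induced from specific ambient spaces, above all the potentials $\log\sum|s_j|^2$ of projectively induced metrics. Hulin \cite{hu} proved that a compact \K--Einstein submanifold of $\C P^N$ has positive scalar curvature. Arezzo, Li and Loi \cite{all} excluded non-compact Ricci-flat submanifolds as well, which is the finite dimensional case of a conjecture in \cite{lsz}. For positive scalar curvature, non-homogeneous examples were excluded by Arezzo, Loi and Zuddas \cite{alz} on toric manifolds of dimension at most $4$, and by Loi and Caib\u{a}r \cite{lc} on compact surfaces.

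We answer both parts of the Problem negatively, in every dimension and every \K\ class. Precise definitions are in Section \ref{secprel}. Our elementary functions include all finite compositions of algebraic functions, exponentials and logarithms, and also implicit functions such as the $\theta$ above.

\begin{theo}\label{main1}
Let $g$ be a Ricci-flat \K\ metric on a projective manifold of positive dimension. Then no local \K\ potential of $g$ is elementary.
\end{theo}

This does not decide the second question, because the potential of an algebraic metric need not be elementary. Indeed, flat metrics on abelian varieties are algebraic. We show that, up to finite quotients, they are the only examples.

\begin{theo}\label{main2}
A Ricci-flat \K\ metric on a projective manifold is algebraic on some non-empty open set if and only if it is flat.
\end{theo}

The two kinds of formula cannot be combined either. Whichever algebraic background form is used in Yau's equation, its solution is nowhere elementary in the non-flat case.

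\begin{theo}\label{main3}
Let $\omega$ be the \K\ form of a Ricci-flat metric $g$ on a projective manifold $M$. Let $\omega_0$ be a closed, real analytic, algebraic $(1,1)$-form defined on all of $M$. If $\omega=\omega_0+\ddb\varphi$ on some non-empty open set, with $\varphi$ elementary, then $g$ is flat.
\end{theo}

Our first step resembles the treatment of toric metrics in \cite[Lemma 4.1, Proposition 4.2]{alz}. There the supposed formula is substituted into the Einstein equation, which becomes an algebraic identity, and the identity is refuted by specializing its variables. We do the same with an unknown formula. We regard $z$ and $\bar z$ as independent, following Calabi \cite{ca}, and we freeze $\bar z$. For a projectively induced metric this amounts to the use of Bochner coordinates in \cite{hu}.

The frozen identity forces the holomorphic volume form to be a product of holomorphic $1$-forms on a branched cover of $M$. This can happen, for instance on a Kummer surface. The main new step is to let the frozen point move over all of $M$. Hodge theory then shows that the real Chern classes of $M$ vanish, and hence that the curvature vanishes.

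Section \ref{secprel} contains the definitions, the frozen identity and two lemmata on forms with poles. Theorem \ref{main1} is proved in Section \ref{secelem}. Section \ref{seccov} is devoted to the vanishing of the Chern classes. In Section \ref{secalg} we deduce Theorems \ref{main2} and \ref{main3} and say which formulas they do not exclude.

\section{Algebraic and elementary metrics}\label{secprel}

Projective manifolds are assumed connected. Let $M$ be one, of dimension $n\geq1$, and let $\Mb$ be the same smooth manifold with the opposite complex structure. It is again projective, and the field $\C(M\times\Mb)$ is generated by the rational functions of $M$ and their conjugates. We identify $M$ with the diagonal $\Delta\subset M\times\Mb$. A real analytic germ at $p\in M$ is the restriction of a unique holomorphic germ at $(p,p)$, which we denote by the same letter. \K--Einstein metrics are real analytic in holomorphic coordinates \cite{dk}.

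Fix algebraically independent $z_1,\dots,z_n\in\C(M)$. They are local coordinates on a Zariski open set. A real analytic form
$$\omega_0=\tfrac i2\sum G_{j\bar k}\,dz_j\wedge d\bar z_k$$
on a connected open set is {\em algebraic} if every $G_{j\bar k}$ is algebraic over $\C(M\times\Mb)$. This does not depend on the choice of the $z_j$, and by the identity theorem it can be checked on any smaller open set.

Let now $S$ be any projective manifold. An {\em elementary tower} over $S$ is a chain
$$\C(S)=K_0\subset K_1\subset\dots\subset K_r$$
of fields of meromorphic germs at a point of $S$ with the following property. For each $i$ we have $K_{i+1}=K_i(\theta)$, where $\theta$ solves an equation
\begin{equation}\label{step}
R_0(\theta)+\sum_{l\geq1}c_l\log R_l(\theta)=0
\end{equation}
with finitely many $c_l\in\C$ and $R_l\in K_i(T)$, and the equation is non-degenerate:
\begin{equation}\label{nondeg}
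R_0'(\theta)+\sum_{l\geq1}c_l\,R_l'(\theta)/R_l(\theta)\not\equiv0 .
\end{equation}
Equations without logarithms give all algebraic extensions. The equations $\log\theta-f=0$ and $\theta-\log f=0$ give exponentials and logarithms.

A germ is {\em elementary over $S$} if it belongs to an elementary tower. Finitely many elementary germs lie in a common tower. By differentiating (\ref{step}) one sees that every $K_i$ is stable under the rational vector fields of $S$. A germ remains elementary when it is pulled back by a morphism of projective manifolds which is a local biholomorphism at the point in question. Finally, a real analytic function on an open subset of $M$ is {\em elementary} if its germs are elementary over $M\times\Mb$.

A compact Ricci-flat \K\ manifold has a finite unramified cover with trivial canonical bundle \cite{be}. If the manifold is projective so is the cover, and algebraic forms and elementary functions pull back to it. In proving our non-existence statements we may therefore assume that $M$ carries a nowhere vanishing holomorphic $n$-form $\sigma$.

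\begin{lemma}\label{freeze}
Let $M$ carry such a form $\sigma$ and a Ricci-flat \K\ form $\omega$. Let $p$ be a point where the $z_j$ are coordinates. Suppose that $\omega=\omega_0+\ddb\varphi$ near $p$, with $\omega_0$ closed and real analytic and $\varphi$ elementary. Then, for $(x,y)$ in a dense open subset of a neighbourhood of $(p,p)$, the germs at $x$
$$\alpha_k=\sum_jG_{j\bar k}(\cdot,y)\,dz_j,\qquad w_k=\frac{\del\varphi}{\del\bar z_k}(\cdot,y)$$
have the following properties. The $\alpha_k$ are closed, the $w_k$ are elementary over $M$, and
\begin{equation}\label{frozen}
(\alpha_1+dw_1)\wedge\dots\wedge(\alpha_n+dw_n)=c\,\sigma,\qquad c\in\C^* .
\end{equation}
\end{lemma}

\begin{proof}
The logarithm of $|\omega^n/(\sigma\wedge\bar\sigma)|$ is pluriharmonic on $M$, hence constant. Write $\sigma=h\,dz_1\wedge\dots\wedge dz_n$. After rescaling $\sigma$ we have
$$\det\Big(G_{j\bar k}+\frac{\del^2\varphi}{\del z_j\del\bar z_k}\Big)(x,y)=h(x)\overline{h(y)}$$
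on the diagonal, and therefore in a neighbourhood of $(p,p)$. For fixed $y$ this is (\ref{frozen}). In the same way $\del\omega_0=0$ gives $d\alpha_k=0$.

Take a tower containing $\varphi$. Write each $\del\varphi/\del\bar z_k$, and each coefficient of each $R_l$, as a quotient of polynomials in the appropriate generators of the tower, with coefficients in $\C(M\times\Mb)$. Choose $(x,y)$ at which all these coefficients and all the generators are holomorphic. Require also that none of the following vanishes there: the denominators, including those of the $R_l(\theta)$; the $R_l(\theta)$ with $l\geq1$; the expressions (\ref{nondeg}). This excludes a proper analytic subset. Setting the second variable equal to $y$ now gives an elementary tower over $M$ which contains the $w_k$.
\end{proof}

To exploit (\ref{frozen}) we must integrate forms with poles. Let $Z$ be a projective manifold of dimension $n$ and $D$ a simple normal crossing divisor. Call a smooth function on $Z\setminus D$ {\em mild} if near every point of $Z$, in coordinates with $D=\{t_1\cdots t_k=0\}$, it is a polynomial in
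$$1/t_1,\dots,1/t_k,\ \log|t_1|^2,\dots,\log|t_k|^2$$
with smooth coefficients. The functions $1/\bar t_j$ are not allowed. A form is mild if its coefficients are. Mild forms are stable under products and under $\del$. They are also stable under pull-back by a surjective morphism $Z'\to Z$, provided the divisor chosen on $Z'$ contains the preimage of $D$.

The next lemma is a variant of the fact that a non-zero holomorphic form is not exact on any Zariski open set \cite{de}. Its proof uses the classical construction of principal values by analytic continuation (compare \cite{at}, \cite{hl}).

\begin{lemma}\label{stokes}
Let $\gamma$ be a holomorphic $n$-form on $Z$. If $\gamma=\del\eta$ on $Z\setminus D$ for a mild $(n-1,0)$-form $\eta$, then $\gamma=0$.
\end{lemma}

\begin{proof}
Let $\rho$ be the squared norm, for a smooth hermitian metric, of a section of $\mathcal O(D)$ defining $D$. For a mild $(n,n)$-form $\psi$, the integral $\int_Z\rho^\lambda\psi$ converges when $\re\lambda$ is large. We claim that it extends holomorphically to the connected set
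$$\Lambda=\{\re\lambda>-1/2\}\setminus\{1,2,3,\dots\}.$$

By a partition of unity it is enough to consider integrals
$$\int \phi\, e^{\lambda\chi}\prod_{j=1}^k|t_j|^{2\lambda_j}t_j^{-m_j}\,dV,$$
with $\phi,\chi$ smooth and $\phi$ compactly supported. Indeed, the logarithms are produced by differentiating in the $\lambda_j$ before setting $\lambda_j=\lambda$. If $m_j\geq2$, we integrate by parts using
$$\frac{\del}{\del t}\big(|t|^{2\lambda}t^{1-m}\big)=(\lambda+1-m)|t|^{2\lambda}t^{-m}.$$
This lowers $m_j$ by one, at the cost of a pole at the positive integer $\lambda_j=m_j-1$. Once all $m_j\leq1$, the integral converges for $\re\lambda_j>-1/2$. The claim follows.

For $\re\lambda$ large, the $(n-1,n)$-form $\rho^\lambda\eta\wedge\bar\gamma$ is $C^1$ on $Z$. Stokes' theorem gives
$$\int_Z\rho^\lambda\,\gamma\wedge\bar\gamma=-\lambda\int_Z\rho^\lambda\,\del\log\rho\wedge\eta\wedge\bar\gamma .$$
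The left-hand side converges on all of $\Lambda$. Since $\del\log\rho$ is mild, the claim applies to the right-hand side. At $\lambda=0$ we obtain $\int_Z\gamma\wedge\bar\gamma=0$.
\end{proof}

\begin{lemma}\label{oneform}
A closed rational $1$-form $\alpha$ on $Z$ with poles in $D$ can be written as $\alpha=\beta+\del u$, where $\beta$ is a holomorphic $1$-form on $Z$ and $u$ is mild.
\end{lemma}

\begin{proof}
Cover $Z$ by finitely many polydiscs $V_a$ adapted to $D$. Integrating Laurent series, we can write $\alpha=df_a+\sum c_j\,dt_j/t_j$ on $V_a$. Here $f_a$ is meromorphic with poles in $D$, and $c_j$ is the residue of $\alpha$ along $\{t_j=0\}$. Then $u_a=f_a+\sum c_j\log|t_j|^2$ is mild and $\del u_a=\alpha$.

On $V_a\cap V_b$ the function $u_a-u_b$ is the sum of $f_a-f_b$ and a smooth function, and it is killed by $\del$. Hence $d(f_a-f_b)$ has no poles, so $u_a-u_b$ is smooth. Let $u'=\sum\chi_au_a$, where $\{\chi_a\}$ is a partition of unity. On $V_b$ we have $\alpha-\del u'=\del(u_b-u')$, so $\alpha-\del u'$ is a smooth $\del$-closed $(1,0)$-form on $Z$. By the Hodge theorem it equals $\beta+\del u''$, with $\beta$ holomorphic and $u''$ smooth.
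\end{proof}

\section{The proof of Theorem \ref{main1}}\label{secelem}

We need a higher dimensional version of Liouville's theorem that abelian integrals of the first kind are not elementary. As in the one-variable theory (\cite{ritt}; see \cite{risch} for implicit functions), we remove the transcendental elements of a tower one at a time.

Let $F\supset\C$ be a field with $\C$-linear derivations $\del_1,\dots,\del_n$. They extend uniquely to an algebraic closure $F^{\rm alg}$. We write $F[\log]$ for the polynomial ring over $F$ in independent symbols $\ell_a$, $a\in F^*$, with $\del_j\ell_a=\del_ja/a$. An element $f$ is a {\em divergence} in a ring if $f=\sum_j\del_jH_j$ with all $H_j$ in that ring.

\begin{lemma}\label{descent}
Let $K_0\subset\dots\subset K_r$ be an elementary tower over an $n$-dimensional projective manifold. Let $\del_j=\del/\del z_j$ for a transcendence basis $z_1,\dots,z_n$ of $K_0$. If $f\in K_0$ is a divergence in $K_r$, then it is a divergence in $K_0^{\rm alg}[\log]$.
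\end{lemma}

\begin{proof}
Suppose that $f=\sum\del_jH_j$ in $K_{i+1}^{\rm alg}[\log]$, where $K_{i+1}=K_i(\theta)$. Put $F=K_i^{\rm alg}$ and $A=F[\log]$. By descending induction it suffices to show that $f$ is a divergence in $A$. We may assume that $\theta$ is transcendental over $F$, since otherwise there is nothing to prove.

Choose a finite extension $L$ of $F(\theta)$ such that all $H_j$ lie in $L[\log]$. In the notation of (\ref{step}), let $u=R_0(\theta)$ and $v_l=R_l(\theta)$. Then
\begin{equation}\label{horizontal}
\del_ju+\sum_lc_l\,\del_jv_l/v_l=0 .
\end{equation}
By (\ref{nondeg}), the relative differential
$$\vartheta=du+\sum_lc_l\,dv_l/v_l\in\Omega_{L/F}$$
is non-zero, so it is a basis of $\Omega_{L/F}$. It is pulled back from the projective line over $F$, and therefore has a pole at some place of $L/F$. Completing at this place, we embed $L$ in $F((t))$. For a given uniformizer $t$ write
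$$v_l=a_lt^{m_l}\exp\epsilon_l(t),\qquad a_l\in F^*,\quad \epsilon_l\in tF[[t]],$$
and set
$$m=\sum c_lm_l,\qquad \epsilon=\sum c_l\epsilon_l,\qquad \ell=\sum c_l\ell_{a_l}\in A .$$

For $\lambda\in A$, let $A((\tau))_\lambda$ be the ring of formal Laurent series over $A$ with the derivations
\begin{equation}\label{twisted}
\del_j\Big(\sum b_\nu\tau^\nu\Big)=\sum(\del_jb_\nu+\nu b_\nu\,\del_j\lambda)\,\tau^\nu .
\end{equation}
We shall find $\lambda$ and an $F$-algebra homomorphism $\iota:L\to A((\tau))_\lambda$, given by a substitution $t\mapsto\tau\exp w$ with $w\in\tau A[[\tau]]$, such that
\begin{equation}\label{horizontal2}
\del_j\iota(u)+\sum_lc_l\,\del_j\iota(v_l)/\iota(v_l)=0 .
\end{equation}

\smallskip\noindent
{\em Case 1: $u$ has a pole.} Choose $t$ so that $u=t^{-k}$ with $k\geq1$, and take $\lambda=0$. By the formal implicit function theorem, the equation
$$\exp(-kw)-1+\tau^k\big(\ell+mw+\epsilon(\tau\exp w)\big)=0$$
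has a solution $w\in\tau A[[\tau]]$. The equation says that $\iota(u)+\ell+mw+\epsilon(\tau\exp w)=\tau^{-k}$. Applying $\del_j$ gives (\ref{horizontal2}).

\smallskip\noindent
{\em Case 2: $u=u_0+\epsilon_0(t)$ with $u_0\in F$ and $\epsilon_0\in tF[[t]]$.} Since $\vartheta$ has a pole, $m\neq0$. Replacing $t$ by $t\exp((\epsilon_0+\epsilon)/m)$, we may assume that $\epsilon_0+\epsilon=0$. Take $w=0$ and $\lambda=-(u_0+\ell)/m$. The left-hand side of (\ref{horizontal2}) is then $\del_j(u_0+\ell+m\lambda)=0$.

\smallskip
In both cases $\del_j\circ\iota-\iota\circ\del_j$ is a derivation from $L$ to the $L$-algebra $A((\tau))_\lambda$, and it vanishes on $F$. By (\ref{horizontal}) and (\ref{horizontal2}), the corresponding linear map on $\Omega_{L/F}$ kills the basis $\vartheta$. Hence $\iota$ commutes with the $\del_j$.

For $h\in L^*$ we have $\iota(h)=h_0\tau^\nu\exp\delta$, with $h_0\in F^*$ and $\delta\in\tau A[[\tau]]$. Setting $\iota(\ell_h)=\ell_{h_0}+\nu\lambda+\delta$ extends $\iota$ to $L[\log]$, and the extension still commutes with the $\del_j$. Thus $f=\sum\del_j\iota(H_j)$. By (\ref{twisted}), taking the coefficient of $\tau^0$ exhibits $f$ as a divergence in $A$.
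\end{proof}

\begin{prop}\label{decomp}
Let $S$ be a projective manifold of dimension $n\geq1$, let $\gamma$ be a holomorphic $n$-form on $S$, and let $\alpha_1,\dots,\alpha_n$ be closed rational $1$-forms. Suppose that, near some point,
$$\gamma=(\alpha_1+dw_1)\wedge\dots\wedge(\alpha_n+dw_n)$$
with $w_1,\dots,w_n$ elementary over $S$. Then $\gamma=\beta_1\wedge\dots\wedge\beta_n$ for some holomorphic $1$-forms $\beta_k$ on $S$. If all the $\alpha_k$ vanish, then $\gamma=0$.
\end{prop}

\begin{proof}
Holomorphic forms are birational invariants. After blowing up we may therefore assume that the poles of the $\alpha_k$ lie in a simple normal crossing divisor. Write $\alpha_k=\beta_k+\del u_k$ as in Lemma \ref{oneform}, taking $\beta_k=0$ and $u_k=0$ if $\alpha_k=0$. Replacing one factor at a time, we find
\begin{equation}\label{tele}
\alpha_1\wedge\dots\wedge\alpha_n-\beta_1\wedge\dots\wedge\beta_n=\del\eta_1,
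\end{equation}
where
$$\eta_1=\sum_k(-1)^{k-1}u_k\,\beta_1\wedge\dots\wedge\beta_{k-1}\wedge\alpha_{k+1}\wedge\dots\wedge\alpha_n$$
is mild. The same computation shows that the rational form
$$\gamma-\alpha_1\wedge\dots\wedge\alpha_n=f\,dz_1\wedge\dots\wedge dz_n$$
is the differential of a form with elementary coefficients. By Lemma \ref{descent}, $f=\sum\del_jH_j$ with $H_j\in E[\log]$, for some finite extension $E$ of $\C(S)$.

Let $Z\to S$ be a smooth projective model of $E$. By resolution of singularities we can choose it so that one simple normal crossing divisor $D\subset Z$ contains all of the following: the preimage of the divisor on $S$; the points where the $z_j$ are not coordinates; the poles of the coefficients of the $H_j$; the zeros and poles of the finitely many $a$ for which $\ell_a$ occurs in the $H_j$.

On $Z\setminus D$ we have $\del\log|a|^2/\del z_j=\del_ja/a$. We may thus substitute $\log|a|^2$ for $\ell_a$ in the identity $f=\sum\del_jH_j$. This gives $f\,dz_1\wedge\dots\wedge dz_n=\del\eta_2$ with $\eta_2$ mild on $Z$. By (\ref{tele}), the pull-back to $Z$ of the holomorphic form $\gamma-\beta_1\wedge\dots\wedge\beta_n$ equals $\del(\eta_1+\eta_2)$. It vanishes by Lemma \ref{stokes}.
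\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $M$ carries a nowhere vanishing holomorphic $n$-form $\sigma$. If some local potential is elementary, Lemma \ref{freeze} with $\omega_0=0$ gives $c\,\sigma=dw_1\wedge\dots\wedge dw_n$, with $c\neq0$ and the $w_k$ elementary over $M$. Proposition \ref{decomp} then gives $\sigma=0$, which is absurd.
\end{proof}

\section{Families of branched covers and Chern classes}\label{seccov}

An algebraic form on $M$ becomes rational on a branched cover of $M\times\Mb$. If the form is real analytic on all of $M$, one sheet of this cover is unbranched along the whole diagonal. This is the description of Nash functions due to Artin and Mazur \cite{am}. We include the proof in the form we need.

\begin{lemma}\label{cover}
Let $\omega_0$ be a real analytic algebraic $(1,1)$-form on $M$. Then there are a projective manifold $Y$ of dimension $2n$, a morphism
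$$q=(\pi,f):Y\to M\times\Mb,$$
a connected neighbourhood $N$ of $\Delta$ and a holomorphic open embedding $s:N\to Y$, such that:
\begin{enumerate}
\item $q\circ s$ is the identity of $N$;
\item each coefficient $G_{j\bar k}$ of $\omega_0$ is the pull-back by $s$ of a rational function on $Y$;
\item over a non-empty Zariski open set $B^\circ\subset\Mb$, the morphism $f$ is smooth, with connected fibres $Y_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\omega_0$ extends holomorphically to a connected neighbourhood $N$ of $\Delta$. Its coefficients $G_{j\bar k}$ are meromorphic on $N$. Inside the field of meromorphic functions on $N$, they generate a finite extension $L$ of $\C(M\times\Mb)$. Let $q_0:Y_0\to M\times\Mb$ be the normalization of $M\times\Mb$ in $L$.

Let $O\subset M\times\Mb$ be an affine open set. The regular functions on $q_0^{-1}(O)$ are the elements of $L$ which are integral over the coordinate ring of $O$. They are locally bounded on $N\cap O$, hence holomorphic there. This defines a holomorphic section $s:N\to Y_0$ of $q_0$ satisfying (2).

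The set $s(N)$ is closed and analytic in $q_0^{-1}(N)$, of pure dimension $2n$. Since $Y_0$ is normal, it is locally irreducible, so $s(N)$ is open. In particular $s(N)$ lies in the smooth locus of $Y_0$. Let $Y\to Y_0$ be a projective resolution which is an isomorphism over the smooth locus. Then $s$ lifts to $Y$.

The map $y\mapsto s(y,y)$ is a continuous section of $f$. By generic smoothness, $f$ is smooth over a non-empty Zariski open set $B^\circ$. The connected components of its fibres form a finite covering space of $B^\circ$, which is connected because $f^{-1}(B^\circ)$ is. This covering has a continuous section, so it has degree one.
\end{proof}

The next proposition is the central step. Its proof uses a flat unitary subbundle of a Hodge bundle, of the kind which appears in Fujita's decomposition \cite{fu}. We construct it directly.

\begin{prop}\label{chern}
Let $\sigma$ be a nowhere vanishing holomorphic $n$-form on $M$, and let $Y$, $s$ and $B^\circ$ be as in Lemma \ref{cover}. Suppose that for one point $y_0\in B^\circ$ there are holomorphic $1$-forms $\beta_1,\dots,\beta_n$ on $Y_{y_0}$ with
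\begin{equation}\label{product}
\beta_1\wedge\dots\wedge\beta_n=\pi^*\sigma|_{Y_{y_0}} .
\end{equation}
Then $c_k(M)=0$ in $H^{2k}(M,\R)$ for every $k\geq1$.
\end{prop}

\begin{proof}
{\em Step 1: we may assume that the $\beta_k$ stay holomorphic under parallel transport.}
Let $\mathcal H^k$ be the local system on $B^\circ$ with fibres $H^k(Y_y,\C)$. We identify holomorphic forms on $Y_y$ with their classes. Fix a \K\ form $\kappa$ on $Y$, and consider on $\mathcal H^1$ and $\mathcal H^n$ the flat hermitian forms
$$Q_1(a,b)=i\int_{Y_y}a\wedge\bar b\wedge\kappa^{n-1},\qquad Q_n(a,b)=i^{n^2}\int_{Y_y}a\wedge\bar b .$$
The Hodge decompositions are orthogonal for these forms. Moreover $Q_1$ is positive definite on $H^{1,0}$ and negative definite on $H^{0,1}$, while $Q_n$ is positive definite on $H^{n,0}$.

Let $\mathcal V\subset\mathcal H^n$ be the largest local subsystem whose fibre at every $y$ lies in $H^{n,0}(Y_y)$. The form $\pi^*\sigma$ is closed on $Y$, so its restrictions $\sigma_y$ to the fibres form a flat section of $\mathcal V$. Let $\Pi:\mathcal H^n\to\mathcal V$ be the $Q_n$-orthogonal projection. It is flat, and it kills $H^{p,q}$ whenever $q>0$. Define
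$$\mathcal K=\{a\in\mathcal H^1\ :\ \Pi(a\wedge a_2\wedge\dots\wedge a_n)=0\ \text{ for all }a_2,\dots,a_n\in\mathcal H^1\}.$$
This is a local subsystem, and each of its fibres contains $H^{0,1}(Y_y)$. Its $Q_1$-orthogonal complement $\mathcal U$ is therefore a local subsystem with fibres in $H^{1,0}(Y_y)$. In particular $Q_1$ is positive definite on $\mathcal U$. So $\mathcal U$ has unitary monodromy, and $\mathcal H^1=\mathcal U\oplus\mathcal K$.

Let $\beta_k'$ be the component of $\beta_k$ in $\mathcal U_{y_0}$. The image of $\bigwedge^n\mathcal U$ in $\mathcal H^n$ is a local subsystem of type $(n,0)$, so it lies in $\mathcal V$. Hence
$$\beta_1'\wedge\dots\wedge\beta_n'=\Pi(\beta_1'\wedge\dots\wedge\beta_n')=\Pi(\beta_1\wedge\dots\wedge\beta_n)=\sigma_{y_0}.$$
We replace $\beta_k$ by $\beta'_k$. Parallel transport along any path from $y_0$ to $y$ now takes $\beta_1,\dots,\beta_n$ to holomorphic $1$-forms on $Y_y$ whose product is $\sigma_y$.

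\medskip\noindent
{\em Step 2: extension of $\mathcal U$ to a compact base.}
Take a connected finite unramified cover of $B^\circ$ on which the monodromy of the lattice $H^1(Y_y,\Z)$ is the identity modulo $3$. By the Riemann existence theorem and resolution of singularities, this cover has the form $B\setminus D$. Here $B$ is a projective manifold, $D$ is a simple normal crossing divisor, and the covering map extends to a generically finite morphism $\mu:B\to\Mb$.

By the monodromy theorem \cite[Lemma 4.5]{sch}, the eigenvalues of the monodromy of $\mu^*\mathcal H^1$ around a component of $D$ are roots of unity. They are congruent to $1$ modulo $3$ as algebraic integers, so they equal $1$. On $\mu^*\mathcal U$ this monodromy is also unitary, hence it is the identity. The loops around the components of $D$ normally generate the kernel of $\pi_1(B\setminus D)\to\pi_1(B)$. Thus $\mu^*\mathcal U$ extends to a unitary local system $\mathcal U_B$ on $B$.

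\medskip\noindent
{\em Step 3: evaluation on the diagonal.}
We also regard $\mu$ as a smooth map to $M$. Let $T^*M$ be the holomorphic cotangent bundle, and put $s_y=s(\cdot,y)$. For $b\in B\setminus D$ and $y=\mu(b)$, define a linear map
$$e_b:(\mathcal U_B)_b\to T^*_yM,\qquad e_b(\beta)=(s_y^*\beta)|_y .$$
We claim that these maps extend to a smooth bundle map $e:\mathcal U_B\to\mu^*T^*M$ over all of $B$.

Given a point of $B$, choose a small ball $W$ around it and a small coordinate ball $V\subset M$ such that $\mu(W)\subset V$ and $V\times\mu(W)\subset N$. Let $\beta$ be a flat section of $\mathcal U_B$ over $W$. For $b\in W\setminus D$ write
$$s_{\mu(b)}^*\beta(b)=\sum_ja_j(x,b)\,dx_j\qquad\text{on }V.$$
A flat section of $\mathcal H^1$ which lies in the Hodge bundle $f_*\Omega^1_{Y/B^\circ}$ is a holomorphic section of that bundle. Hence the $a_j$ are holomorphic on $V\times(W\setminus D)$.

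Each $s_y$ is a section of $\pi$, and the pull-back by $\pi$ of a \K\ form of $M$ is bounded by a multiple of $\kappa$. Therefore
$$\int_V\sum_j|a_j(x,b)|^2\,dV(x)\leq C\,Q_1(\beta(b),\beta(b)),$$
with $C$ independent of $b$. The right-hand side is constant, because $\beta$ is flat. By the mean value inequality, the $a_j$ are bounded on $V'\times(W\setminus D)$ for every $V'\Subset V$. By Riemann's extension theorem they are holomorphic on $V\times W$. The formula $e_b(\beta(b))=\sum a_j(\mu(b),b)\,dx_j$ gives the required extension.

\medskip\noindent
{\em Step 4: the Chern classes.}
Fix $b_0\in B\setminus D$ above $y_0$. Let $\Gamma=\pi_1(B,b_0)$ and let $\tilde B$ be the universal cover of $B$, so that $\mathcal U_B=\tilde B\times_\Gamma\mathcal U_{y_0}$. Let $G$ be the closure of the image of $\Gamma$ in the unitary group of $\mathcal U_{y_0}$. It is a compact Lie group, on which $\Gamma$ acts by left translations. Consider the bundle
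$$\varpi:P=\tilde B\times_\Gamma G\to B .$$

A point $[\tilde b,h]\in P$ above $b$ determines the vectors $\xi_k=[\tilde b,h\beta_k]\in(\mathcal U_B)_b$. We claim that
\begin{equation}\label{frame}
e_b(\xi_1)\wedge\dots\wedge e_b(\xi_n)=\sigma|_{\mu(b)} .
\end{equation}
Suppose first that $b\notin D$ and that $h$ lies in the image of $\Gamma$. Then the $\xi_k$ are the parallel transports of the $\beta_k$ along a path in $B$, which can be chosen to avoid $D$. By Step 1 their product is $\sigma_y$, where $y=\mu(b)$. Since $\pi\circ s_y$ is the identity, (\ref{frame}) follows. Such points are dense in $P$, so by Step 3 the identity holds everywhere.

Since $\sigma$ vanishes nowhere, the $e_b(\xi_k)$ form a global frame of $\varpi^*\mu^*T^*M$. Thus $\varpi^*\mu^*c_k(M)=0$ for all $k\geq1$.

It remains to check that $\varpi^*$ and $\mu^*$ are injective on real cohomology. Take a left invariant volume form on $G$ of total mass $1$ (the constant $1/|G|$ if $G$ is finite). Its pull-back to $\tilde B\times G$ is closed and $\Gamma$-invariant. It therefore descends to a closed form $\nu$ on $P$ with integral $1$ on every fibre. Multiplication by $\nu$, followed by integration along the fibres, is a left inverse of $\varpi^*$. Finally, $\mu$ is a map of non-zero degree between closed oriented manifolds, so $\mu^*$ is injective.
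\end{proof}

\section{The algebraic case}\label{secalg}

We begin with the more general of the two remaining theorems.

\begin{proof}[Proof of Theorem \ref{main3}]
For $n=1$ there is nothing to prove, so let $n\geq2$. We may assume that $M$ carries a nowhere vanishing holomorphic $n$-form $\sigma$. Apply Lemma \ref{cover} to $\omega_0$. Then choose $(x,y)\in N$ as in Lemma \ref{freeze}, with $y\in B^\circ$.

The map $s(\cdot,y)$ identifies a neighbourhood of $x$ with an open subset of the projective manifold $Y_y$, and its inverse is $\pi$. Under this identification the $\alpha_k$ are the restrictions of rational $1$-forms on $Y_y$, by Lemma \ref{cover}(2). These forms are closed, because they are closed on an open set and $Y_y$ is connected. The $w_k$ are elementary over $Y_y$.

By (\ref{frozen}) and Proposition \ref{decomp}, the restriction of $\pi^*\sigma$ to $Y_y$ is a product of $n$ holomorphic $1$-forms. Proposition \ref{chern} gives $c_2(M)=0$ in real cohomology. For a Ricci-flat \K\ metric with curvature tensor $R$, the Chern--Weil formula reads
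$$\int_Mc_2(M)\wedge\omega^{n-2}=C_n\int_M|R|^2\,\omega^n,\qquad C_n>0$$
(see \cite[Chapter 2]{besse}). Hence $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The \K\ form $\omega$ of a Ricci-flat metric is real analytic on $M$. If it is algebraic on some open set, it is therefore algebraic on $M$. Theorem \ref{main3} then applies with $\omega_0=\omega$ and $\varphi=0$.

Conversely, suppose that the metric is flat. By Bieberbach's theorem $M$ is finitely covered by a complex torus $A$ on which the metric is translation invariant, and $A$ is projective. On $A$ we have $\omega=\frac i2\sum\beta_j\wedge\bar\beta_j$, where the $\beta_j$ are holomorphic, hence rational, $1$-forms. The coefficients of $\omega$ thus lie in $\C(A\times\overline A)$, which is a finite extension of $\C(M\times\Mb)$.
\end{proof}

It follows that algebraic approximations of bounded degree, even piecewise ones, cannot converge to a non-flat Calabi--Yau metric.

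\begin{corol}
Let $g$ be a non-flat Ricci-flat \K\ metric on a projective manifold, and let $V$ be a non-empty connected open set on which $z_1,\dots,z_n$ are coordinates. For every $d$ there is $\varepsilon>0$ with the following property. If $\tilde g_{j\bar k}$ are functions on $V$ which satisfy equations $P_{jk}(z,\bar z,\tilde g_{j\bar k})=0$, with $P_{jk}$ non-zero polynomials of degree at most $d$, then
$$\max_{j,k}\,\sup_V|\tilde g_{j\bar k}-g_{j\bar k}|\geq\varepsilon .$$
\end{corol}

\begin{proof}
Otherwise a sequence of such functions converges to the $g_{j\bar k}$ on $V$. Normalize the coefficient vectors of the polynomials to have length one, and pass to a subsequence. In the limit we obtain non-zero polynomials with $P_{jk}(z,\bar z,g_{j\bar k})=0$. Each of them involves its last variable, because the $z_j$ and $\bar z_j$ are algebraically independent. So $g$ is algebraic on $V$, against Theorem \ref{main2}.
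\end{proof}

\begin{remar}
Unlike Theorem \ref{main1}, Theorem \ref{main2} cannot follow from the Monge--Amp\`ere equation on a small open set. On the Kummer surface of an abelian surface $A$, a flat metric of $A/\{\pm1\}$ is an algebraic solution of $\omega^2=c\,\sigma\wedge\bar\sigma$ away from the sixteen exceptional curves. It does not extend to a smooth metric across them, so Lemma \ref{cover} does not apply to it.
\end{remar}

\begin{remar}
Our results do not exclude every conceivable closed formula. They leave open potentials built from elliptic integrals or theta functions, and potentials defined by systems of transcendental equations which cannot be solved one unknown at a time as in (\ref{step}). They also leave open metrics which have transcendental elementary coefficients but are not of the form in Theorem \ref{main3}. Finally, the coordinates we use are those of the projective variety $M$. We do not know whether a non-flat Calabi--Yau metric can be algebraic for an unrelated real algebraic structure on the underlying smooth manifold.
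\end{remar}

\end{document}
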